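\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\sQ{\mathcal Q}
\def\sK{\mathcal K}
\def\sB{\mathcal B}
\def\ep{\epsilon}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{A triple correlation of Hecke eigenvalues with a fixed shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be Hecke cusp forms of level one, with $g$ holomorphic, and fix an integer $h\neq0$. We prove that
\[\sum_{n\leq X}\lambda_f(n)^2\lambda_g(n+h)\ll X^{1-\delta}\]
for an absolute constant $\delta>0$. Earlier methods for such sums save a power of $\log X$ or require an average over the shift. The same bound holds when $\lambda_f(n)^2$ is replaced by the coefficients of $\zeta(s)^\nu L(s,\pi)$, where $\pi$ is a cusp form of level one on $\GL_3$ and $\nu$ is any non-negative integer.

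The main step is an estimate for $\lambda_g(n)$ in arithmetic progressions, on average over moduli of the critical size $X^{2/3}$. We obtain it from bounds for sums of Kloosterman sums with factorable moduli.
\end{abstract}

\maketitle

\section{Introduction}
Let
\[g(z)=\sum_{n=1}^\infty\lambda_g(n)n^{\frac{\kappa-1}2}e(nz),\qquad e(z):=\exp(2\pi iz),\]
be a normalized holomorphic Hecke cusp form of weight $\kappa$ on $\SL_2(\Z)$. Put $\lambda_g(n)=0$ for $n\leq0$, and fix an integer $h\neq0$. The shifted convolution problem asks for cancellation in
\begin{equation}\label{eq:shifted}
\sum_{n\leq X}\xi(n)\lambda_g(n+h)
\end{equation}
when the $\xi(n)$ are the coefficients of an $L$-function.

For $L$-functions of degree two, a power saving in \eqref{eq:shifted} goes back to Selberg \cite{Se} and Good \cite{Go}. In 1995 Pitt \cite{Pi1} obtained one for $\zeta(s)^3$. His later work on shifted primes \cite{Pi2} contains bilinear estimates which apply to higher powers of $\zeta(s)$. In 2013 Munshi \cite{Mu} obtained a power saving for cusp forms on $\GL_3$, and Xi \cite{Xi} improved the exponent.

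Now let $f$ be a holomorphic or Maass Hecke cusp form on $\SL_2(\Z)$, and take $\xi(n)=\lambda_f(n)^2$. The associated Rankin--Selberg $L$-function has degree four. The usual form of the circle method breaks down in this degree, because Voronoi summation with moduli near $X^{1/2}$ turns a sum of length $X$ into another of the same length. Methods based on multiplicativity, such as those of Holowinsky \cite{Ho} and of Jiang and L\"u \cite{JL}, save a power of $\log X$. For triple correlations of Hecke eigenvalues, the power savings known to us involve an average over the shift; see Blomer \cite{Bl} and Lin \cite{Li}. Our main result requires no such average.

\begin{theorem}\label{thm:triple}
There is an absolute constant $\delta>0$ such that, for $f$, $g$ and $h$ as above,
\[\sum_{n\leq X}\lambda_f(n)^2\lambda_g(n+h)\ll_{f,g,h}X^{1-\delta}.\]
\end{theorem}

For example, Ramanujan's function satisfies $\sum_{n\leq X}\tau(n)^2\tau(n+1)\ll X^{\frac{35}2-\delta}$.

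We deduce this from a result for $L$-functions of arbitrarily large degree. Let $\pi$ be a cuspidal automorphic representation of ${\rm PGL}_3$ over $\mathbb Q$ which is unramified at all finite places. For integers $\nu\geq0$ write
\[L(s,\pi)=\sum_{n=1}^\infty\frac{A(n)}{n^s},\qquad \zeta(s)^\nu L(s,\pi)=\sum_{n=1}^\infty\frac{A_\nu(n)}{n^s}.\]

\begin{theorem}\label{thm:general}
There is an absolute constant $\delta>0$ such that, uniformly in integers $b\geq1$,
\[\sum_{n\leq X/b}A_\nu(n)\lambda_g(bn+h)\ll_{\pi,g,h,\nu}X^{1-\delta}.\]
\end{theorem}

When $\nu=b=1$ we must bound sums of $A(m)\lambda_g(lm+h)$ over $l\asymp L$ and $m\asymp X/L$. Munshi's method applies when $L$ is a small power of $X$. Bilinear estimates of Pitt's type apply when $X^\ep\leq L\leq X^{\frac13-\ep}$, and Weil's bound suffices when $L\geq X^{\frac13+\ep}$. The obstacle is the range $L\approx X^{1/3}$. We treat it without using any property of $A(m)$ beyond its mean square, and so we also obtain the following.

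\begin{theorem}\label{thm:level}
There is an absolute constant $\delta>0$ such that, for $1\leq M\leq X$ and $\ep>0$,
\[\sum_{m\leq M}\Bigg|\sum_{\substack{n\leq X\\ n\equiv h\ (\mathrm{mod}\ m)}}\lambda_g(n)\Bigg|\ll_{g,h,\ep}X^{1-\delta}+(MX)^{\frac12+\ep}.\]
\end{theorem}

This saves a power of $X$ whenever $M\leq X^{1-\ep}$. The same critical range is familiar for the divisor function. There the method of Selberg and Hooley handles $m\leq X^{\frac23-\ep}$, and Fouvry \cite{Fo} treated $X^{\frac23+\ep}\leq m\leq X^{1-\ep}$ on average. Fouvry and Iwaniec \cite{FI}, Irving \cite{Ir}, and Grimmelt and Merikoski \cite{GM} obtained results in the gap by exploiting factorizations of $m$. We instead factor the auxiliary moduli in Jutila's circle method \cite{Ju}, a device which is due to Munshi \cite{Mu}.

The constants $\delta$ are effective, but they are small and we have not optimized them. Our argument uses the factor $\zeta(s)$ of the Rankin--Selberg square. It does not cover cusp forms on $\GL_4$, or products $\lambda_{f_1}(n)\lambda_{f_2}(n)$ with $f_1\neq f_2$.

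The paper is arranged as follows. Section~\ref{sec:back} collects facts about Kloosterman sums, Voronoi summation and the circle method. In Section~\ref{sec:three} we state three estimates for bilinear sums. The estimate for the critical range is proved in Section~\ref{sec:critical}, and the other two are proved in Sections~\ref{sec:bilinear} and~\ref{sec:gl3}. The last two sections deduce the theorems.

From now on, implied constants may depend on $f$, $g$, $\pi$, $h$, $\nu$, on the constant $\eta$ introduced below, and on the arbitrarily small number $\ep>0$.

\section{Background}\label{sec:back}
Let $X$ be large and set
\[Y:=X^\eta,\qquad Q:=YX^{\frac12},\]
where $\eta>0$ is a sufficiently small absolute constant. We write $U\lessapprox V$ if $U\ll Y^CV$ for an absolute constant $C$ which does not depend on $\eta$. A quantity is \emph{negligible} if it is $O(X^{-100})$.

A smooth function $W$ is \emph{admissible} if it is supported in $[1,2]$ and $W^{(j)}\ll_jY^j$ for all $j\geq0$. We also fix an even, everywhere positive Schwartz function $w$ whose Fourier transform $\widehat w$ is supported in $[-1,1]$.

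Define
\[S(a,b;c):=\sumstar_{x\bmod c}e\Big(\frac{ax+b\bar x}c\Big),\qquad \Kl(a;c):=c^{-\frac12}S(a,1;c).\]
These sums are real, and $S(a,b;c)=c^{1/2}\Kl(ab;c)$ if $(a,c)=1$. We have Weil's bound
\begin{equation}\label{eq:weil}
S(a,b;c)\ll(a,b,c)^{\frac12}c^{\frac12+\ep},
\end{equation}
where $\ep$ may be omitted if $c$ has a bounded number of divisors. For coprime $c_1$ and $c_2$ we have
\begin{equation}\label{eq:mult}
\Kl(a;c_1c_2)=\Kl(a\bar c_2^{\,2};c_1)\Kl(a\bar c_1^{\,2};c_2).
\end{equation}
We need the following standard consequence of Deligne's work \cite{De}.

\begin{lemma}\label{lem:corr}
Let $p$ be an odd prime, and let $\phi_1,\phi_2\in\F_p(x)$ be non-constant of degree at most two. Suppose that some $x_0\in\F_p$ is a zero or a pole of $\phi_1$, but is neither a zero nor a pole of $\phi_2$. Then for all $t\in\F_p$ we have
\[\sum_{x\in\F_p}\Kl(\phi_1(x);p)\Kl(\phi_2(x);p)\,e\Big(\frac{tx}p\Big)\ll p^{\frac12},\]
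where poles are omitted from the sum and the implied constant is absolute.
\end{lemma}

\begin{proof}
Up to sign, $\Kl(\,\cdot\,;p)$ is the trace function of a rank two sheaf $\mathcal F$ which is lisse and pure of weight zero on $\mathbb G_m$. Its geometric monodromy group is $\SL_2$, its monodromy at $0$ is unipotent and non-trivial, and it is totally wild at $\infty$ \cite[Theorems 4.1.1 and 11.1]{Ka}. Since $\SL_2$ is connected, the sheaves $\phi_i^*\mathcal F$ are geometrically irreducible. Their conductors are bounded.

The sheaf $\phi_1^*\mathcal F$ is ramified at $x_0$, while every twist of $\phi_2^*\mathcal F$ by a linear additive character is lisse there. So the two are not geometrically isomorphic. The lemma now follows from the quasi-orthogonality of the trace functions of non-isomorphic irreducible sheaves \cite[\S5]{FKMS}.
\end{proof}

The coefficients of $g$ satisfy Deligne's bound $\lambda_g(n)\ll n^\ep$ and Wilton's bound
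\begin{equation}\label{eq:wilton}
\sum_{n\leq x}\lambda_g(n)e(n\theta)\ll x^{\frac12+\ep},
\end{equation}
which is uniform in real $\theta$. For $(a,q)=1$ and $F\in C_c^\infty(0,\infty)$, the Voronoi formula is
\begin{equation}\label{eq:vor2}
\sum_n\lambda_g(n)e\Big(-\frac{an}q\Big)F(n)=\frac{2\pi i^\kappa}q\sum_{k\geq1}\lambda_g(k)e\Big(\frac{\bar ak}q\Big)\int_0^\infty F(x)J_{\kappa-1}\Big(\frac{4\pi\sqrt{kx}}q\Big)dx.
\end{equation}
Suppose that $F$ is supported on $x\asymp X$ and that $F^{(j)}\ll_j(T/X)^j$ with $T\geq1$. Then integration by parts shows that the integral in \eqref{eq:vor2} is
\begin{equation}\label{eq:decay}
\ll_jX\Big(1+\frac{kX}{T^2q^2}\Big)^{-j}\qquad\text{for every }j\geq0.
\end{equation}

Let $A(n,d)$ denote the Fourier coefficients of $\pi$, with $A(1,n)=A(n)=\overline{A(n,1)}$. Rankin--Selberg theory gives
\begin{equation}\label{eq:rs}
\sum_{n\leq x}|A(n)|^2\ll x^{1+\ep}.
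\end{equation}
Together with the Hecke relation $A(n,d)=\sum_{c\mid(n,d)}\mu(c)A(n/c,1)A(1,d/c)$, this yields
\begin{equation}\label{eq:rs2}
\sum_{n\leq x}\frac{|A(n,d)|^2}n\ll d\,(dx)^\ep.
\end{equation}

\begin{lemma}\label{lem:vor3}
Let $W$ be admissible, let $1\ll M\ll X$, and put $N:=Y^4Q^3/M$. There are functions $\omega_\pm$ with $\int|\omega_\pm(t)|\,dt\ll Y$ such that, for all $q\asymp Q$ and $(a,q)=1$, the sum $\sum_mA(m)W(m/M)e(am/q)$ differs by a negligible amount from
\[\Big(\frac Mq\Big)^{\frac12}\sum_\pm\int_{-\infty}^\infty\omega_\pm(t)\,q^{3it}\sum_{d\mid q}\ \sum_{n\leq N/d^2}\frac{A(n,d)}{n^{\frac12}(d^2n)^{it}}\,S\Big(\bar a,\pm n;\frac qd\Big)dt.\]
\end{lemma}

\begin{proof}
By the formula of Miller and Schmid \cite[Theorem 1.18]{MS}, the sum equals
\[q\sum_\pm\sum_{d\mid q}\sum_{n\geq1}\frac{A(n,d)}{dn}S\Big(\bar a,\pm n;\frac qd\Big)\frac1{2\pi i}\int_{(\sigma)}\Big(\frac{Md^2n}{q^3}\Big)^{-s}G_\pm(s)\widetilde W(-s)\,ds.\]
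Here $\widetilde W$ is the Mellin transform, and $G_\pm(s)$ is a linear combination of the quotients $L_\infty(1+s,\tilde\pi\otimes\chi)/L_\infty(-s,\pi\otimes\chi)$ with $\chi\in\{1,{\rm sgn}\}$. These quotients are holomorphic for $\sigma=\re s\geq-\frac12$, where they are $\ll_\sigma(1+|s|)^{3\sigma+\frac32}$. We also have $\widetilde W(-s)\ll_{\sigma,j}(1+|s|/Y)^{-j}$. Taking $\sigma$ large shows that the terms with $d^2n>N$ are negligible. For the other terms we take $\sigma=-\frac12$.
\end{proof}

The next lemma replaces $\lambda_g(n+h)$ by a sum of Kloosterman sums whose moduli are at our disposal.

\begin{lemma}\label{lem:circle}
Let $\sQ$ be a set of $\gg QX^{-\ep}$ integers $q\asymp Q$, all of whose prime factors exceed $X^{1/10}$. Suppose that $\xi(n)$ is supported on $n\asymp X$ and that $\sum|\xi(n)|^2\ll X^{1+\ep}$. Then
\[\sum_n\xi(n)\lambda_g(n+h)\ll\frac{X^{1+\ep}}Y+\frac Y{X^{\frac14}}\sup\Bigg|\sum_{q\in\sQ}c_q\sum_n\xi(n)\,e\Big(\frac{\theta n}X\Big)\Kl\big(k(n+h);q\big)\Bigg|,\]
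where the supremum is over $1\leq k\leq Y^3$, $|\theta|\leq1$, and complex numbers with $|c_q|\leq1$.
\end{lemma}

\begin{proof}
Let $\Phi:=\sum_{q\in\sQ}\varphi(q)\gg Q^2X^{-\ep}$. Let $I(x)$ be $X/(2\Phi)$ times the number of reduced fractions $a/q$ with $q\in\sQ$ and $|x-a/q|\leq1/X$. Jutila's inequality \cite{Ju} (see also \cite{Mu}) states that
\[\int_0^1|1-I(x)|^2\,dx\ll\frac{XQ^{2+\ep}}{\Phi^2}\ll\frac{X^\ep}{Y^2}.\]
Fix $U\in C_c^\infty(0,\infty)$ with $U((n+h)/X)=1$ on the support of $\xi$. Our sum is
\[\int_0^1\Big(\sum_n\xi(n)e\big((n+h)x\big)\Big)\Big(\sum_n\lambda_g(n)U\Big(\frac nX\Big)e(-nx)\Big)dx.\]
By \eqref{eq:wilton}, Cauchy--Schwarz and Parseval, inserting $I(x)$ changes this by $O(X^{1+\ep}/Y)$.

The new integral is the average of the integrand over the points $x=a/q+\theta/X$ with $|\theta|\leq1$. Apply \eqref{eq:vor2} to the second factor. By \eqref{eq:decay} with $T=1$, the terms with $k>Y^3$ are negligible. The remaining $k$ are coprime to $q$, so the sum over $a$ is $q^{1/2}\Kl(k(n+h);q)$. The lemma follows since $X^{1+\ep}Y^3\Phi^{-1}Q^{-1/2}\ll YX^{-1/4}$.
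\end{proof}

\section{Three estimates for bilinear sums}\label{sec:three}
Suppose that $L,M\gg1$ and $LM\asymp X$. Let $(\alpha_m)$ be supported on $m\asymp M$ and let $(\beta_l)$ be supported on $l\asymp L$, with
\begin{equation}\label{eq:hyp}
\sum_m|\alpha_m|^2\ll MX^\ep,\qquad\beta_l\ll X^\ep.
\end{equation}
We study the sum
\[\sB:=\sum_m\sum_l\alpha_m\beta_l\,\lambda_g(lm+h).\]
By Cauchy--Schwarz and the divisor bound, $\xi=\alpha*\beta$ satisfies the hypothesis of Lemma~\ref{lem:circle}.

The first estimate is a version of Munshi's theorem \cite{Mu} with some uniformity in $l$.

\begin{proposition}\label{prop:gl3}
Suppose that $\alpha_m=A(m)W(m/M)$ with $W$ admissible, and that $L\leq X^{1/15}$. Then $\sB\ll X^{1+\ep}/Y$.
\end{proposition}

The second is a bilinear estimate of the kind introduced by Pitt \cite{Pi2}.

\begin{proposition}\label{prop:bilinear}
If $L^2\leq M$, then
\[\sB\ll X^{1+\ep}\Big(L^{-\frac12}+(L^2/M)^{\frac1{10}}\Big).\]
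\end{proposition}

We prove both of these below in the form which we need. The third estimate is the new ingredient.

\begin{theorem}\label{thm:critical}
Suppose that $\beta_l=W(l/L)$ with $W$ admissible, and that
\[Y^{-10}X^{\frac13}\leq L\leq Y^{10}X^{\frac13}.\]
Then $\sB\ll X^{1+\ep}/Y$.
\end{theorem}

To prove it we apply Lemma~\ref{lem:circle} with moduli $q=q_0q_1$, and then Poisson summation in $l$. As in \cite{Mu} and \cite{Zh}, we keep $q_0$ outside the square in the Cauchy--Schwarz inequality. With $q_1\approx X^{1/6}$, the diagonal and the off-diagonal each give exactly the trivial bound. However, the off-diagonal still contains a bilinear form in Kloosterman sums modulo $q_0$. We find cancellation in it by factoring $q_0$, following Heath-Brown \cite{HB} and Blomer and Mili\'cevi\'c \cite{BM}. This allows us to enlarge $q_1$, and so to reduce the diagonal as well.

\section{Proof of Theorem~\ref{thm:critical}}\label{sec:critical}

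\subsection{The moduli}
Set
\[R:=X^{\frac{12}{90}},\qquad Q_1:=X^{\frac{16}{90}},\qquad P:=YX^{\frac{17}{90}},\qquad Q_0:=RP,\qquad H:=\frac{Y^2Q}L.\]
Then $Q_0Q_1=Q$. Up to bounded powers of $Y$, the sizes of $H$, $L$ and $M$ are $X^{15/90}$, $X^{30/90}$ and $X^{60/90}$. Since $\eta$ is small, we have
\begin{equation}\label{eq:order}
R\leq H,\qquad2H<Q_1,\qquad2Q_1<P,\qquad8Q<M<QQ_1.
\end{equation}
Let $\sQ$ be the set of products $q=rpq_1$ of primes $r\in[R,2R]$, $p\in[P,2P]$ and $q_1\in[Q_1,2Q_1]$. We write $q_0=rp$.

We apply Lemma~\ref{lem:circle} and expand $e(\theta lm/X)$ in its Taylor series. This separates $l$ from $m$ at a bounded cost, because the functions $(x/3)^iW(x)$ are admissible uniformly in $i\geq0$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\mathcal T:=\sum_{q\in\sQ}c_q\sum_m\alpha_m\sum_lW\Big(\frac lL\Big)\Kl\big(k(lm+h);q\big)\lessapprox X^{\frac54-\frac1{180}}
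\end{equation}
for $1\leq k\leq Y^3$ and $|c_q|\leq1$. Note that $(hk,q)=1$.

\subsection{Poisson summation in $l$}
Opening the Kloosterman sum, we find that the sum over $l$ equals
\begin{equation}\label{eq:poisson}
\frac L{q^{\frac12}}\sum_{u\in\Z}\widehat W\Big(-\frac{uL}q\Big)\sumstar_{\substack{a\bmod q\\ am\equiv u\ (\mathrm{mod}\ q)}}e\Big(\frac{ha+k\bar a}q\Big).
\end{equation}
The terms with $|u|>H$ are negligible. Put $d=(m,q)$. The inner sum is empty unless $(u,q)=d$. In that case $a$ is determined modulo $q/d$, and the sum is $O(d^{1/2})$ by \eqref{eq:weil}.

If $d>1$ then $d\geq R$. There are at most $2H/d$ relevant values of $u$ when $d<q$, and only $u=0$ occurs when $d=q$. For each divisor $d$ of $m$ there are $O(Q/d)$ multiples of $d$ in $\sQ$. So the terms with $d>1$ contribute
\begin{equation}\label{eq:noncoprime}
\ll X^{1+\ep}\big(Q^{\frac12}HR^{-\frac32}+1\big)\lessapprox X^{\frac54-\frac1{30}}
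\end{equation}
to $\mathcal T$.

Let $\mathcal T_0$ be the contribution of the terms with $d=1$ and $|u|\leq H$. In these terms $a\equiv u\bar m$. We apply Cauchy--Schwarz in $m$ for each $q_0$. This gives
\begin{equation}\label{eq:T0}
|\mathcal T_0|^2\ll\frac{L^2}Q\,Q_0^2\,MX^\ep\max_{q_0}\Sigma(q_0),
\end{equation}
where
\[\Sigma(q_0):=\sum_{(m,q_0)=1}w\Big(\frac mM\Big)\Bigg|\sum_{q_1\nmid m}\sum_u\gamma_{q_1,u}\,e\Big(\frac{hu\bar m+k\bar um}{q_0q_1}\Big)\Bigg|^2.\]
The coefficients $\gamma_{q_1,u}$ are bounded and independent of $m$. They vanish unless $|u|\leq H$ and $(u,q_0q_1)=1$. We expand the square and call the variables $(q_1,u_1)$ and $(q_2,u_2)$.

\subsection{Treatment of the terms with $q_1=q_2$}
Put $q=q_0q_1$. Since $M>q$, Poisson summation in $m$ leaves only the zero frequency. By \eqref{eq:weil}, the sum over $m$ is $\ll M(u_1-u_2,q)^{1/2}q^{-1/2}$. So these terms contribute
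\begin{equation}\label{eq:diag}
\ll Q_1M\big(H+H^2Q^{-\frac12}\big)\lessapprox X^{\frac{91}{90}}
\end{equation}
to $\Sigma(q_0)$.

\subsection{Treatment of the terms with $q_1\neq q_2$}
Put $c=q_0q_1q_2$, so that $c>M$ by \eqref{eq:order}. By Poisson summation, the sum over $m$ is
\[\frac Mc\sum_{|j|\leq c/M}\widehat w\Big(\frac{jM}c\Big)\sumstar_{m\bmod c}e\Big(\frac{hu_1\bar m+k\bar u_1m}{q_0q_1}-\frac{hu_2\bar m+k\bar u_2m}{q_0q_2}+\frac{jm}c\Big).\]
The complete sum is a product of Kloosterman sums modulo $q_1$, $q_2$ and $q_0$. The factor modulo $q_1$ is independent of $u_2$, and it is $O(Q_1^{1/2})$ since $q_1\nmid hu_1$. Likewise, the factor modulo $q_2$ is independent of $u_1$ and is $O(Q_1^{1/2})$. The factor modulo $q_0$ is $S(a_1,a_2;q_0)$, where
\[a_1=h(u_1q_2-u_2q_1)\overline{q_1q_2},\qquad a_2=(kq_2\bar u_1-kq_1\bar u_2+j)\overline{q_1q_2}.\]
Hence each pair $(q_1,q_2)$ contributes $O(c^{1/2}\max_j|E_j|)$ to $\Sigma(q_0)$, where
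\[E_j=q_0^{-\frac12}\sum_{u_1}\sum_{u_2}\gamma'_{u_1}\gamma''_{u_2}S(a_1,a_2;q_0).\]
Here $\gamma'$ and $\gamma''$ are bounded, and they are supported on $|u_i|\leq H$ with $(u_i,q_0q_i)=1$.

\begin{lemma}\label{lem:E}
We have $E_j\lessapprox X^{19/60}$.
\end{lemma}

\begin{proof}
If $(u_1q_2-u_2q_1,q_0)=1$, then $q_0^{-1/2}S(a_1,a_2;q_0)=\Kl(a_1a_2;q_0)$. If this greatest common divisor is $d>1$, then the two sides differ by $O(d^{1/2})$. Since $2H<Q_1$, the integers $u_1q_2-u_2q_1$ are distinct and non-zero, and they are $O(HQ_1)$. So $O(HQ_1/d)$ of them are divisible by $d$. Using \eqref{eq:mult}, we obtain
\[E_j=\sum_{u_1}\sum_{u_2}\gamma'_{u_1}\gamma''_{u_2}\Kl(a_1a_2\bar p^{\,2};r)\Kl\big(\phi_{u_2}(u_1);p\big)+O\big(HQ_1R^{-\frac12}\big),\]
where
\[\phi_u(x):=\frac{h\,(q_2x-q_1u)\big(kq_2+(j-kq_1\bar u)x\big)}{(rq_1q_2)^2\,x}\in\F_p(x).\]
Each $\phi_u$ has degree at most two, and its only finite pole is at $0$.

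The Kloosterman sum modulo $r$ is bounded, and it depends on $u_2$ only through its class modulo $r$. We split the sum over $u_2$ into these classes and apply Cauchy--Schwarz over $u_1$ and the class. The square of the absolute value of the double sum is then
\begin{equation}\label{eq:second}
\ll RH\sum_{\substack{0<|u|,|u'|\leq H\\ u\equiv u'\ (\mathrm{mod}\ r)}}\Bigg|\sum_{0<|x|\leq H}\Kl(\phi_u(x);p)\Kl(\phi_{u'}(x);p)\Bigg|.
\end{equation}

The non-zero point $x_0=q_1u\bar q_2\in\F_p$ is a zero of $\phi_u$. It is a zero of $\phi_{u'}$ only if
\[u'\equiv u\qquad\text{or}\qquad kq_2+(j-kq_1\overline{u'})x_0\equiv0\pmod p.\]
Since $2H<p$, this happens for at most two values of $u'$ for each $u$. For these we bound the sum over $x$ by $O(H)$.

There are $O(H^2/R)$ other pairs. For them, Lemma~\ref{lem:corr} and completion give the bound $O(P^{1/2}\log P)$. So \eqref{eq:second} is $\ll RH^3+H^3P^{1/2}\log P$, and
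\[E_j\ll R^{\frac12}H^{\frac32}+H^{\frac32}P^{\frac14+\ep}+HQ_1R^{-\frac12}\lessapprox X^{\frac{114}{360}}+X^{\frac{107}{360}}+X^{\frac{100}{360}}.\qedhere\]
\end{proof}

\subsection{Conclusion of the proof}
By Lemma~\ref{lem:E}, the terms with $q_1\neq q_2$ contribute
\[\lessapprox Q_1^2(QQ_1)^{\frac12}X^{\frac{19}{60}}\lessapprox X^{\frac{64+61+57}{180}}=X^{\frac{91}{90}}\]
to $\Sigma(q_0)$. This matches \eqref{eq:diag}. From \eqref{eq:T0} we obtain
\[|\mathcal T_0|^2\lessapprox X^{\frac{60-45+58+60+91}{90}}=X^{\frac52-\frac1{90}}.\]
Together with \eqref{eq:noncoprime} this gives \eqref{eq:goal}. Lemma~\ref{lem:circle} now shows that
\[\sB\ll X^{1+\ep}/Y+Y^CX^{1-\frac1{180}}\]
with $C$ absolute, and Theorem~\ref{thm:critical} follows when $\eta$ is small.\qed

\section{Poincar\'e series and the proof of Proposition~\ref{prop:bilinear}}\label{sec:bilinear}
Following Selberg \cite{Se}, we write a shifted convolution sum as an inner product with a Poincar\'e series. Fix a non-zero smooth function $\psi\geq0$ supported in $[1,2]$, and define
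\[w_0(x):=\int_0^\infty\psi(v)(vx)^{\kappa-1}e^{-4\pi vx}\,\frac{dv}v\qquad(x>0).\]
This function is positive and bounded, and it decays exponentially.

\begin{lemma}\label{lem:poincare}
Suppose that $L^2\leq M$. Let $l_1,l_2\asymp L$ be distinct, and put $d=(l_1,l_2)$. Then
\[D(l_1,l_2):=\sum_{m\geq1}w_0\Big(\frac mM\Big)\lambda_g(l_1m+h)\lambda_g(l_2m+h)\ll X^\ep d^{\frac54}L^{\frac12}M^{\frac34}.\]
\end{lemma}

\begin{proof}
Write $l_i=db_i$, and put $\rho:=h(b_2-b_1)\neq0$ and $Z:=b_1b_2dM\asymp L^2M/d$. The function
\[g_d(z):=\frac1d\sum_{t\bmod d}e\Big(-\frac{th}d\Big)g\Big(z+\frac td\Big)\]
consists of the terms of $g$ with $n\equiv h\pmod d$. It has weight $\kappa$ under the matrices in $\Gamma_0(d^2)$ whose diagonal entries are congruent modulo $d$. Moreover $y^{\kappa/2}g_d(z)\ll1$ uniformly in $d$, where $z=x+iy$. It follows that
\[F(z):=(b_1b_2)^{\frac\kappa2}y^\kappa g_d(b_2z)\overline{g_d(b_1z)}\]
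is $O(1)$. It is invariant under the group $\Gamma$ of matrices in $\Gamma_0(l_1l_2)$ whose lower right entry is $\pm1$ modulo $d$. Counting the index of $\Gamma$, we find that the norm of $F$ in $L^2(\Gamma\backslash\mathbb H,\,y^{-2}dx\,dy)$ satisfies
\begin{equation}\label{eq:Fnorm}
\|F\|^2\ll X^\ep L^2d.
\end{equation}

Define
\[\mathcal P(z):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\psi(Z\im\gamma z)\,e(\rho\re\gamma z).\]
Unfolding $\langle F,\mathcal P\rangle$ selects the pairs with $b_2n_1-b_1n_2=\rho$ and $n_1\equiv n_2\equiv h\pmod d$. Since $(b_1,b_2)=1$, these are exactly the pairs $n_i=l_im+h$ with $m\in\Z$. Thus
\[\langle F,\mathcal P\rangle=(b_1b_2)^{\frac\kappa2}\sum_m\lambda_g(n_1)\lambda_g(n_2)(n_1n_2)^{\frac{\kappa-1}2}\int_0^\infty\psi(Zy)y^{\kappa-1}e^{-2\pi(b_2n_1+b_1n_2)y}\,\frac{dy}y.\]
For $m>|h|$, replacing $n_i$ by $l_im$ in the weights changes them by a factor $1+O(m^{-1}+M^{-1})$. Only $O(1)$ other terms are non-zero. Therefore
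\begin{equation}\label{eq:unfold}
D(l_1,l_2)=(b_1b_2)^{-\frac12}\langle F,\mathcal P\rangle+O(X^\ep).
\end{equation}

Unfolding also gives
\[\|\mathcal P\|^2\ll Z+\sum_{c\equiv0\ (\mathrm{mod}\ l_1l_2)}|S_\Gamma(\rho,\rho;c)|\int_{\mathbb H}\psi(Zy)\,\psi\Big(\frac{Zy}{c^2|z|^2}\Big)\frac{dx\,dy}{y^2}.\]
Here $S_\Gamma(\rho,\rho;c)$ is the part of $S(\rho,\rho;c)$ in which the variable is $\pm1$ modulo $d$. Detecting this condition with additive characters and using \eqref{eq:weil}, we get $S_\Gamma(\rho,\rho;c)\ll(\rho,c)^{1/2}c^{1/2+\ep}$.

The integrand vanishes unless $y\asymp1/Z$ and $|z|\asymp1/c$. So the integral is $O(Z/c)$, and it is zero unless $c\ll Z$. Since $(b_2-b_1,b_1b_2)=1$, we have $(\rho,l_1l_2)\leq|h|d^2$. Hence
\begin{equation}\label{eq:Pnorm}
\|\mathcal P\|^2\ll X^\ep Z\Big(1+\frac{dZ^{\frac12}}{L^2}\Big)\ll X^\ep d^{-\frac12}LM^{\frac32},
\end{equation}
where the last step uses $L^2\leq M$. The lemma follows from \eqref{eq:Fnorm}, \eqref{eq:unfold} and \eqref{eq:Pnorm} by Cauchy--Schwarz.
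\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bilinear}]
Cauchy--Schwarz gives
\[|\sB|^2\ll MX^\ep\sum_{l_1,l_2\asymp L}|D(l_1,l_2)|.\]
We always have $D(l_1,l_2)\ll MX^\ep$. For $l_1\neq l_2$, a weighted geometric mean of this bound and Lemma~\ref{lem:poincare} gives
\[D(l_1,l_2)\ll X^\ep(l_1,l_2)\,M\,(L^2/M)^{\frac15}.\]
Since $\sum_{l_1,l_2\asymp L}(l_1,l_2)\ll L^2X^\ep$, we conclude that $|\sB|^2\ll X^{2+\ep}\big(L^{-1}+(L^2/M)^{1/5}\big)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:gl3}}\label{sec:gl3}
We follow the method of \cite{Mu}. In this section put $Q_0:=YX^{1/3}$ and $Q_1:=X^{1/6}$. Let $\sQ$ be the set of products $q=q_0q_1$ of primes $q_i\in[Q_i,2Q_i]$.

For fixed $l$, the factor $e(\theta lm/X)$ in Lemma~\ref{lem:circle} can be absorbed into $W$. We will show that
\begin{equation}\label{eq:goal3}
\mathcal T_l:=\sum_{q\in\sQ}c_q\sum_mA(m)W\Big(\frac mM\Big)\Kl\big(k(lm+h);q\big)\lessapprox X^{\frac76}
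\end{equation}
for $l\asymp L$ and $1\leq k\leq Y^3$. Summing over $l$ then gives $\sB\ll X^{1+\ep}/Y+Y^CLX^{11/12}$, which proves the proposition. Note that $(hkl,q)=1$.

We open the Kloosterman sum and apply Lemma~\ref{lem:vor3}. Up to a negligible error, $\mathcal T_l$ is bounded by $O(Y)$ times the supremum of sums of the form
\begin{equation}\label{eq:dual}
M^{\frac12}\Bigg|\sum_{q\in\sQ}c'_q\sum_{d\mid q}\ \sum_{n\leq N/d^2}\frac{A(n,d)}{n^{\frac12}(d^2n)^{it}}\,\sK_d(\pm n;q)\Bigg|.
\end{equation}
Here $|c'_q|\leq1$, and
\begin{align*}
\sK_d(n;q):&=\frac1q\sumstar_{a\bmod q}e\Big(\frac{ha+k\bar a}q\Big)S\Big(\overline{al},n;\frac qd\Big)\\
&=q^{-\frac12}\sumstar_{x\bmod q/d}\Kl\big(h(k+d\,\overline{lx});q\big)\,e\Big(\frac{nx}{q/d}\Big).
\end{align*}

By Parseval, the sum of $|\sK_d(n;q)|^2$ over $n$ modulo $q/d$ is $O(q/d^2)$. Since $N\geq Q$, we obtain
\[\sum_{n\leq N/d^2}|\sK_d(\pm n;q)|^2\ll N/d^2.\]
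If $d>1$ then $d\geq Q_1$. So by \eqref{eq:rs2}, the terms with $d>1$ contribute
\[\ll X^\ep Q(MN/Q_1)^{\frac12}\lessapprox X^{\frac76}\]
to \eqref{eq:dual}. The terms with $d=1$ contribute
\begin{equation}\label{eq:d1}
\ll X^\ep M^{\frac12}\sum_{q_0}\Bigg(\sum_{n\in\Z}w\Big(\frac nN\Big)\Big|\sum_{q_1}c'_{q_0q_1}\sK_1(n;q_0q_1)\Big|^2\Bigg)^{\frac12}.
\end{equation}

Expand the square and call the variables $q_1$ and $q_2$. By Parseval, each pair with $q_1=q_2$ gives $O(N)$. For $q_1\neq q_2$ put $c=q_0q_1q_2$. Poisson summation shows that the sum over $n$ is
\begin{equation}\label{eq:off3}
\ll\frac NQ\sum_{|j|\leq c/N}\Bigg|\sum_{x_1,x_2}\Kl\big(h(k+\overline{lx_1});q_0q_1\big)\Kl\big(h(k+\overline{lx_2});q_0q_2\big)\Bigg|,
\end{equation}
where $x_i$ runs over the units modulo $q_0q_i$, subject to $x_1q_2-x_2q_1\equiv j\pmod c$.

This congruence forces $(j,q_1q_2)=1$, and it determines $x_1$ modulo $q_1$ and $x_2$ modulo $q_2$. By \eqref{eq:mult}, the inner sum is a bounded factor times
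\[\sum_{x\bmod q_0}\Kl(\phi_1(x);q_0)\Kl(\phi_2(x);q_0),\]
with poles omitted, where
\[\phi_1(x)=\frac h{q_1^2}\Big(k+\frac1{lx}\Big),\qquad\phi_2(x)=\frac h{q_2^2}\Big(k+\frac{q_1}{l(q_2x-j)}\Big).\]
The point $0$ is a pole of $\phi_1$. It is not a pole of $\phi_2$, since $0<|j|\ll Q_1$. It is not a zero of $\phi_2$ either, since the integer $klj-q_1$ is coprime to $q_1$ and is smaller than $q_0$ in absolute value.

By Lemma~\ref{lem:corr}, the quantity \eqref{eq:off3} is therefore $\ll NQ^{-1}Q_1Q_0^{1/2}=NQ_0^{-1/2}$. Hence \eqref{eq:d1} is
\[\ll X^\ep(MN)^{\frac12}Q_0\big(Q_1+Q_1^2Q_0^{-\frac12}\big)^{\frac12}\lessapprox X^{\frac34+\frac13+\frac1{12}}=X^{\frac76}.\]
This proves \eqref{eq:goal3}.\qed

\section{Proof of Theorem~\ref{thm:level}}\label{sec:level}
We first combine the estimates for a smooth variable $l$ of any length.

\begin{proposition}\label{prop:smooth}
Suppose that $\beta_l=W(l/L)$ with $W$ admissible. Then
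\[\sB\ll X^{1+\ep}\big(Y^{-1}+L^{-\frac12}\big).\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bilinear} and Theorem~\ref{thm:critical}, we may assume that $L>Y^{10}X^{1/3}$. For $m\asymp M$ put $F(x)=W((x-h)/(mL))$. Then
\[\sum_lW\Big(\frac lL\Big)\lambda_g(lm+h)=\frac1m\sum_{c\mid m}\ \sumstar_{a\bmod c}e\Big(\frac{ah}c\Big)\sum_n\lambda_g(n)e\Big(-\frac{an}c\Big)F(n).\]
After applying \eqref{eq:vor2}, the sum over $a$ becomes $S(h,k;c)$. By \eqref{eq:weil} and \eqref{eq:decay}, the right side is
\[\ll\frac{X^\ep}m\sum_{c\mid m}\frac Xc\,c^{\frac12}\,\frac{Y^2c^2}X\ll X^\ep Y^2m^{\frac12}.\]
Therefore $\sB\ll X^\ep Y^2M^{3/2}\ll X^{1+\ep}Y^{-13}$.
\end{proof}

Next we describe how to remove sharp cutoffs. Choose a smooth function $V$ which equals $1$ on $[\frac12,1]$, is supported within $Y^{-1/2}$ of this interval, and has $V^{(j)}\ll_jY^{j/2}$. Its Mellin transform satisfies
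\[\widetilde V(it)\ll_j(1+|t|)^{-1}\big(1+|t|Y^{-\frac12}\big)^{-j}.\]
If $\sum_{n\leq2X}|\xi(n)|^2\ll X^{1+\ep}$, then Cauchy--Schwarz gives
\begin{equation}\label{eq:unsmooth}
\sum_{X/2<n\leq X}\xi(n)\lambda_g(n+h)=\sum_n\xi(n)\lambda_g(n+h)V\Big(\frac nX\Big)+O\big(X^{1+\ep}Y^{-\frac14}\big).
\end{equation}

When $\xi$ is a Dirichlet convolution, we insert a smooth partition of unity in each variable. This leaves $O(X^\ep)$ pieces, and in each piece the sizes of the variables have product $\asymp X$. We then separate the variables by Mellin inversion of $V$, at the cost of a factor $O(\log X)$. The range $|t|>Y$ is negligible. In the remaining range, each variable carries an admissible weight.

\begin{proof}[Proof of Theorem~\ref{thm:level}]
For $m\leq M$ choose $\alpha_m=\pm1$ so as to remove the absolute values, and put $\alpha_m=0$ for $m>M$. Up to $O(MX^\ep)$, the sum in the theorem is
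\[\sum_{n\leq X}(\alpha*1)(n)\lambda_g(n+h).\]
In the range $X/2<n\leq X$, the variable $l=n/m$ has size $L\gg X/M$. By the discussion above and Proposition~\ref{prop:smooth}, this range contributes
\[\ll X^{1+\ep}Y^{-\frac14}+X^\ep(MX)^{\frac12}.\]
Summing over dyadic ranges proves the theorem with $\delta=\eta/5$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:general} and~\ref{thm:triple}}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By \eqref{eq:rs} and the divisor bound we have $\sum_{n\leq x}|A_\nu(n)|^2\ll x^{1+\ep}$. So the sum in the theorem is trivially
\begin{equation}\label{eq:trivial}
\ll X^{1+\ep}/b.
\end{equation}
It suffices to treat the terms with $X/2<bn\leq X$, and by \eqref{eq:trivial} we may assume that $b\leq Y$.

We use \eqref{eq:unsmooth} and separate variables as in Section~\ref{sec:level}. It remains to bound
\begin{equation}\label{eq:multi}
\sum_{m,l_1,\dots,l_\nu}A(m)W_0\Big(\frac m{L_0}\Big)\prod_{i=1}^\nu W_i\Big(\frac{l_i}{L_i}\Big)\,\lambda_g(bml_1\cdots l_\nu+h),
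\end{equation}
where the $W_i$ are admissible and $bL_0L_1\cdots L_\nu\asymp X$. There are three cases. In each of them, \eqref{eq:hyp} follows from \eqref{eq:rs} and the divisor bound.
\begin{enumerate}
\item Suppose that $L_1\cdots L_\nu\leq X^{1/20}$. We apply Proposition~\ref{prop:gl3} with $l=bl_1\cdots l_\nu$.
\item Suppose that $L_i>X^{1/20}$ for some $i\geq1$. We apply Proposition~\ref{prop:smooth} with $l=l_i$, and combine the other factors into one variable.
\item In the remaining case, some partial product $L_1\cdots L_i$ lies in $[X^{1/20},X^{1/10}]$. We apply Proposition~\ref{prop:bilinear} with $l=l_1\cdots l_i$.
\end{enumerate}
In every case \eqref{eq:multi} is $O(X^{1+\ep}/Y)$. The theorem follows with $\delta=\eta/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
Let $\pi$ be the symmetric square lift of $f$. By Gelbart and Jacquet \cite{GJ} it is automorphic, and it is cuspidal since a form of level one is not dihedral. The Hecke relations give
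\[\sum_{n=1}^\infty\frac{\lambda_f(n)^2}{n^s}=\frac{\zeta(s)L(s,\pi)}{\zeta(2s)}.\]
Therefore
\[\sum_{n\leq X}\lambda_f(n)^2\lambda_g(n+h)=\sum_{d\geq1}\mu(d)\sum_{n\leq X/d^2}A_1(n)\lambda_g(d^2n+h).\]
We use Theorem~\ref{thm:general} for $d\leq X^{\eta/10}$ and \eqref{eq:trivial} for larger $d$. The total is $O(X^{1-\frac\eta{10}+\ep})$, which proves the theorem.
\end{proof}

\end{document}
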